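\documentclass[a4paper,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Mch}{M_{\rm Ch}}
\newcommand{\Mgw}{M_{\rm GW}}
\newcommand{\pa}{\partial}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Collapse of white dwarfs]{Gravitational collapse of white dwarfs at and above the Chandrasekhar mass}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the gravitational Euler--Poisson system in $\R^3$ with Chandrasekhar's equation of state for a white dwarf,
$$P(\rho)=\int_0^{\rho^{1/3}}\frac{w^4\,dw}{\sqrt{1+w^2}}.$$
Below the Chandrasekhar mass $\Mch$, conservation of energy prevents any concentration of mass. Explicit collapsing solutions exist when $P$ is replaced by its scale invariant limit $\frac14\rho^{4/3}$, an approximation which always fails near the surface of the star. We construct classical solutions for the exact equation of state, with a physical vacuum boundary, in which the whole star collapses to a point in finite time. They exist for every mass in an interval $[\Mch,\Mgw)$ and every admissible energy. The radius vanishes like $|t|$ if $M=\Mch$ and like $|t|^{2/3}$ if $M>\Mch$. It follows that a classical solution of mass $M$ can form a point mass if and only if $M\geq\Mch$. The proof carries over to a free boundary problem the construction of minimal mass blow up solutions by Le Coz, Martel and Rapha\"el \cite{LMR}.
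\end{abstract}

\maketitle

\section{Introduction}

In Chandrasekhar's theory \cite{Ch31,Ch39}, a white dwarf is a self-gravitating fluid supported by the pressure of degenerate electrons. In suitable units, its density $\rho\geq0$ and velocity $u$ satisfy
\begin{equation}\label{EP}
{\rm (EP)}\ \ \left\{\begin{array}{l}
\pa_t\rho+\dv(\rho u)=0,\\
\rho(\pa_tu+u\cdot\nabla u)+\nabla P(\rho)+\rho\nabla\phi=0,\\
\Delta\phi=\rho,\quad \lim_{|x|\to\infty}\phi=0,
\end{array}\right.\qquad x\in\R^3,
\end{equation}
with the equation of state
\begin{equation}\label{EOS}
P(\rho)=\int_0^{\rho^{1/3}}\frac{w^4\,dw}{\sqrt{1+w^2}}.
\end{equation}
Thus $P\sim\frac15\rho^{5/3}$ at low density and $P\sim\frac14\rho^{4/3}$ at high density. By a \emph{classical solution} we mean a pair $(\rho,u)$ of class $\mathcal C^1$ which satisfies \eqref{EP} pointwise, with $\rho$ compactly supported in $x$, locally uniformly in time. Such a solution conserves the mass $M=\int\rho$ and the energy
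$$
E=\frac12\int\rho|u|^2+\int U(\rho)-\frac12\int|\nabla\phi|^2,\qquad U(\rho)=\int_0^\rho\sqrt{1+z^{2/3}}\,dz.
$$
We say that a classical solution on $[t_0,0)$ \emph{collapses} if $\rho(t)$ converges weakly as $t\uparrow0$ to a measure which has an atom. The question studied in this paper is to determine the masses for which collapse can occur.

\subsection{The mass critical problem}
Suppose first that \eqref{EOS} is replaced by $P=\frac14\rho^{4/3}$. The system then has a scaling symmetry which preserves the mass. We call \emph{profile} a pair $(W,\delta)$, where $\delta\geq0$ and $W$ is a smooth radial function on the closed unit ball, extended by zero outside, such that
\begin{equation}\label{profile}
\Delta W+W^3=3\delta\ \ \hbox{and}\ \ W>0\ \ \hbox{for $|x|<1$},\qquad W(1)=0,\quad W'(1)<0.
\end{equation}
Its mass is $\int W^3dx$. Each profile generates the homologous solutions
\begin{equation}\label{GWsol}
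\rho=\frac1{\lambda^3}W^3\Big(\frac x\lambda\Big),\qquad u=\frac{\lambda_t}{\lambda}x,\qquad \lambda^2\lambda_{tt}=-\delta,
\end{equation}
found by Goldreich and Weber \cite{GW}, see also \cite{Ma92,FL98}. They collapse when $\lambda$ reaches zero.

There is exactly one profile with $\delta=0$, the Lane--Emden function of index three. Its mass is the \emph{Chandrasekhar mass} $\Mch$, and the density $W^3$ is an extremal of the sharp inequality (see \cite{LY,CCL})
\begin{equation}\label{sharp}
\frac12\int|\nabla\phi|^2\leq\frac34\left(\frac{\int\rho}{\Mch}\right)^{\frac23}\int\rho^{\frac43},\qquad 0\leq\rho\in L^1\cap L^{\frac43}(\R^3).
\end{equation}
The other profiles are heavier.

\begin{lemma}[Goldreich--Weber profiles]\label{le:profiles}
Every profile satisfies $W''(0)<0$ and $W'<0$ on $(0,1]$, and its mass is larger than $\Mch$ if $\delta>0$. There exists $\Mgw>\Mch$ such that every $M\in[\Mch,\Mgw)$ is the mass of a profile.
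\end{lemma}

These facts are classical, and a short proof is given in Appendix \ref{appA}. The numerical computation in \cite{GW}, which we do not use, gives $\Mgw\simeq1.045\,\Mch$.

\subsection{The case $M<\Mch$}
From now on the pressure is given by \eqref{EOS}. Since $U(\rho)>\frac34\rho^{4/3}$ for $\rho>0$, the inequality \eqref{sharp} yields
\begin{equation}\label{below}
E>\frac12\int\rho|u|^2+\frac34\left[1-\Big(\frac{M}{\Mch}\Big)^{\frac23}\right]\int\rho^{\frac43}.
\end{equation}
If $M<\Mch$, the density is therefore bounded in $L^{4/3}$ and there is no collapse, see Cheng, Cheng and Lin \cite{CCL}. In this range there exist steady stars \cite{Ch39,LY}, whose stability is studied in \cite{LS}, and spherically symmetric data of finite energy give rise to global weak solutions \cite{CHLWW}. Note also that \eqref{below} forces $E>0$ when $M=\Mch$.

\subsection{The case $M\geq\Mch$}
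The usual physical interpretation of $\Mch$ is that heavier stars can collapse. To our knowledge, no collapsing solution of \eqref{EP}--\eqref{EOS} has been constructed, for any value of the mass. Our main result provides such solutions, down to the mass $\Mch$ itself.

\begin{theorem}[Collapse of a white dwarf to a point]\label{thm:1}
Let $(W,\delta)$ be a profile and let $M$ be its mass; in particular, $M$ can be any number in $[\Mch,\Mgw)$. Let $E_0\in\R$, with $E_0>0$ if $M=\Mch$. Then there exist $t_0<0$ and a spherically symmetric classical solution of \eqref{EP}--\eqref{EOS} on $[t_0,0)$, with mass $M$ and energy $E_0$, which has the following properties.

\noindent{\rm (i) Regularity.} The set $\{\rho(t)>0\}$ is a ball $\{|x|<R(t)\}$ and $R$ is smooth. The functions $\rho^{2/3}$ and $u$ are smooth for $|x|<R(t)$ and of class $\mathcal C^1$ up to the boundary, where the physical vacuum condition $\pa_r(\rho^{2/3})<0$ holds.

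\noindent{\rm (ii) Collapse rate.} As $t\uparrow0$,
\begin{equation}\label{rates}
R(t)\sim\left(\frac{2E_0}{\int|x|^2W^3dx}\right)^{\frac12}|t|\quad\hbox{if $M=\Mch$},\qquad
R(t)\sim\Big(\frac{9\delta}2\Big)^{\frac13}|t|^{\frac23}\quad\hbox{if $M>\Mch$}.
\end{equation}

\noindent{\rm (iii) Asymptotic shape.} As $t\uparrow0$,
$$
\big\|R\,\rho^{\frac13}(t,R\,\cdot)-W\big\|_{L^\infty(\R^3)}=O(R),\qquad u(t,x)=(1+O(R))\frac{R_t}{R}\,x\quad\hbox{for $|x|\leq R$}.
$$
In particular, $\rho(t)$ converges weakly to a point mass $M$ at the origin.
\end{theorem}

\begin{corollary}[Sharp threshold]\label{cor}
The system \eqref{EP}--\eqref{EOS} has a collapsing classical solution of mass $M$ if and only if $M\geq\Mch$.
\end{corollary}

The corollary is deduced from Theorem \ref{thm:1} in Appendix \ref{appB}.

\medskip

{\it Comments on the result.}

\medskip

{\it 1. Earlier work on collapse.} The closest results are the explicit solutions \eqref{GWsol}, which rely on exact scale invariance. For the power laws $P=\rho^\gamma$ with $1<\gamma<\frac43$, Guo, Had\v zi\'c and Jang \cite{GHJ} constructed collapsing stars close to pressureless ones, also by means of a high order approximate solution. Self-similar solutions were obtained for $\gamma=1$ in \cite{GHJ2} and for $1<\gamma<\frac43$ in \cite{GHJS}. These laws are mass supercritical and have no limiting mass. For kinetic and mean field models of relativistic matter, blow up above a critical mass is proved in \cite{LMR08,FrLe}.

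\medskip

{\it 2. On the method.} Le Coz, Martel and Rapha\"el \cite{LMR}, building on \cite{Me90,RS}, treated a mass critical Schr\"odinger equation whose scaling is broken by a lower order term. They correct the ground state to arbitrary order, and remove the obstruction due to the kernel of the linearized operator by changing the law of the scale $\lambda$. An integration constant in this law fixes the energy. The exact solution is then a limit of solutions which are estimated uniformly, backwards from the singular time. We follow this scheme, with $W$ in the role of the ground state.

Two difficulties are specific to \eqref{EP}. First, the perturbation is singular. However dense the star is, it has an outer layer of relative thickness $\lambda$ where the law $\rho^{4/3}$ is wrong at leading order: the density vanishes like the power $\frac32$ of the distance to the surface, whereas $W^3$ vanishes like its cube. We write the problem as an integral equation in which this layer is a perturbation of size $\lambda$ in the uniform norm, so that no matched expansion is needed. Second, the equation is quasilinear and degenerates at the surface. As in the local theory of physical vacuum \cite{CS,LXZ}, we estimate time derivatives and recover the rest from the equation. The integral form makes these estimates uniform in $\lambda$ and compatible with a finite dimensional approximation. In particular, Theorem \ref{thm:1} does not rely on any Cauchy theory.

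\medskip

{\it 3. Scope.} By \eqref{below}, the theorem covers all possible energies at the minimal mass. For $M\geq\Mgw$, the solution in Corollary \ref{cor} consists of a collapsing star and a detached envelope, and we do not construct a connected collapsing star of arbitrarily large mass. We make no claim of uniqueness or stability. Singularities without concentration of mass, such as shocks, are a different phenomenon, about which Corollary \ref{cor} says nothing.

\subsection{Notation}
The profile $(W,\delta)$ and the energy $E_0$ are fixed from now on, and
$$C_0=\frac{2E_0}{\int|x|^2W^3dx}.$$
We view $W$ as a function of $y\in[0,1]$, so that $W\approx1-y$. Let
\begin{equation}\label{defG0}
m(y)=\int_0^yW^3z^2dz,\qquad\mu=\frac m{y^3},\qquad G_0=-\frac{W'}y=\mu-\delta.
\end{equation}
The last equality is the integrated form of \eqref{profile}. The functions $W$, $\mu$, $G_0$ are smooth in $y^2$, and $G_0>0$ on $[0,1]$ by Lemma \ref{le:profiles}. We use the two scalar products
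$$
(f,g)=\int_0^1fg\,d\nu,\quad d\nu=W^3y^4dy,\qquad\qquad\langle f,g\rangle=\int_0^1fg\,d\tilde\nu,\quad d\tilde\nu=3W^4y^2dy,
$$
and $\|\cdot\|_\alpha$ is the norm of $L^\alpha=L^\alpha(\nu)$. Define
$$
If(y)=\frac3{y^3}\int_0^yf(z)z^2dz,\qquad Jg(y)=\frac1{W^4(y)}\int_y^1g(z)W^3(z)z\,dz,\qquad T=IJ.
$$
These operators preserve positivity and are bounded on $L^\infty$ and on $\mathcal C([0,1])$. By direct integration and Fubini's theorem,
\begin{equation}\label{algebra}
I1=1,\qquad JG_0=\tfrac14,\qquad(If,g)=\langle f,Jg\rangle.
\end{equation}

Let $D=\lambda\pa_\lambda$. For a Banach space $B$, we denote by $\Y^k(B)$ the set of smooth $B$-valued functions $f$, defined for $\lambda>0$ small, such that $\|D^jf(\lambda)\|_B=O(\lambda^k)$ as $\lambda\to0$ for every $j\geq0$. We set $\Y^k=\Y^k(\mathcal C([0,1]))$ and $\Y^\infty=\bigcap_k\Y^k$. Functions of $\lambda$ alone are called scalar. Finally, $\chi:\R\to[0,1]$ is a smooth function with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$. The constants implicit in $\lesssim$ and $\approx$ may depend on $W$, on $E_0$ and on the number of derivatives taken.

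\section{Construction of the collapse profile}

\subsection{An integral equation for the flow}
We first express the specific volume in terms of the pressure. Let $\Gamma=\rho P'(\rho)/P(\rho)$ be the adiabatic index. For $\sigma,q>0$, set
$$
V(\sigma,q)=\frac1{\sigma^3P^{-1}(\sigma^{-4}q)},\qquad V_0(q)=(4q)^{-\frac34},\qquad\omega=(1+\sigma)^{-\frac35},\qquad\kappa=\min(1,\sigma^2).
$$

\begin{lemma}[Equation of state]\label{le:eos}
For $\sigma>0$, $q\in[\frac18,\frac12]$ and $j,k\geq0$,
\begin{gather}
V\approx\omega,\qquad|\pa_q^jV|\lesssim\omega,\qquad|(\sigma\pa_\sigma)^{k+1}\pa_q^jV|\lesssim\kappa\omega,\label{V1}\\
|(\sigma\pa_\sigma)^k\pa_q^j(V-V_0)|\lesssim\kappa,\label{V2}\\
-\pa_qV=\frac V{\Gamma q}\approx\omega,\qquad\Gamma-\frac43\approx\kappa,\label{V3}
\end{gather}
where $\Gamma$ is evaluated at $\rho=P^{-1}(\sigma^{-4}q)$.
\end{lemma}

\begin{proof}
Let $w=\rho^{1/3}$. Then $3\rho P'=w^5(1+w^2)^{-1/2}$, and differentiating $3\rho P'-4P$ in $w$ gives
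$$
3\Gamma-4=\frac{\int_0^wz^4(1+z^2)^{-3/2}dz}{\int_0^wz^4(1+z^2)^{-1/2}dz}.
$$
The two integrals are comparable to $w^5(1+w)^{-3}$ and $w^5(1+w)^{-1}$ respectively. Each satisfies $|(w\pa_w)^kf|\lesssim f$, because its integrand does. Hence
$$|(\rho\pa_\rho)^k(3\Gamma-4)|\lesssim3\Gamma-4\approx(1+w)^{-2}\approx(1+P)^{-\frac12}.$$
Write $V=V_0(q)\Theta(\sigma^{-4}q)$ with $\Theta(z)=(4z)^{3/4}/P^{-1}(z)$. We have $\Theta\approx\min(1,z^{3/20})$ and $\Theta(\infty)=1$. For $z=P(\rho)$ we have $z\pa_z=\Gamma^{-1}\rho\pa_\rho$, so that $z\Theta'=\frac{3\Gamma-4}{4\Gamma}\Theta$. By induction and by integration,
$$|(z\pa_z)^{k+1}\Theta|\lesssim(1+z)^{-\frac12}\Theta,\qquad0\leq1-\Theta\lesssim(1+z)^{-\frac12}.$$
For $z=\sigma^{-4}q$ we have $\Theta\approx\omega$ and $(1+z)^{-1/2}\approx\kappa$, and the estimates follow. The identity in \eqref{V3} is the logarithmic derivative of the definition of $V$.
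\end{proof}

In the rest of the paper $\sigma=\lambda/W(y)$. Thus $\omega$ and $\kappa$ are functions of $(\lambda,y)$, and we write
$$V_\lambda(q)=V(\lambda/W,q).$$
By \eqref{V1}, this function and its derivatives in $(\lambda,q)$ extend continuously by $0$ at $y=1$. The difference $V_\lambda-V_0$ is of order one where $W\lesssim\lambda$. It is small after integration, since
\begin{equation}\label{layer}
\|I\kappa\|_\infty\lesssim\lambda^2+\int_0^1\min\Big(1,\frac{\lambda^2}{(1-y)^2}\Big)dy\lesssim\lambda.
\end{equation}

We label by $y$ the sphere of fluid which encloses the mass $4\pi m(y)$, and we use the scale $\lambda$ as time variable. The radius of this sphere is sought in the form
\begin{equation}\label{ansatz}
r=\lambda\,y\,X^{\frac13}(\lambda,y),\qquad\lambda_t=-\sqrt{\beta(\lambda)/\lambda},
\end{equation}
where $X$ and the scalar function $\beta$ are unknown. Let
$$\theta=-\lambda^2\lambda_{tt}=\tfrac12(\beta-D\beta).$$
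From $\pa_t=-\lambda^{-3/2}\beta^{1/2}D$ we get $\lambda^2r_{tt}=y(\beta D-\theta)(1+D)X^{1/3}$, that is
\begin{equation}\label{defG}
r_{tt}+\frac m{r^2}=\frac{yX^{\frac23}}{\lambda^2}G[X,\beta],\qquad G[X,\beta]:=X^{-\frac23}(\beta D-\theta)(1+D)X^{\frac13}+\mu X^{-\frac43}.
\end{equation}

\begin{lemma}[Reduction]\label{le:red}
Let $\beta>0$ and $X>0$ be smooth on $(0,\lambda_0]$, with values in $\R$ and in $\mathcal C([0,1])$ respectively. Assume that $G=G[X,\beta]>0$, that $q=JG\in[\frac18,\frac12]$, and that
\begin{equation}\label{main}
X=IV_\lambda\big(JG[X,\beta]\big).
\end{equation}
Then \eqref{ansatz} and
\begin{equation}\label{euler}
\rho(t,x)=\frac{W^3(y)}{\lambda^3V_\lambda(q)},\qquad u(t,x)=\frac{r_t}r\,x\qquad\hbox{for $|x|=r(t,y)$},
\end{equation}
with $\rho=0$ for $|x|\geq R(t):=r(t,1)$, define a classical solution of mass $M$ which satisfies {\rm (i)} of Theorem \ref{thm:1}.
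\end{lemma}

\begin{proof}
In the variable $y^2\in[0,1)$, the operator $J$ gains one derivative, and $If=3\int_0^1f(\tau y)\tau^2d\tau$ loses none. Since $G$ contains no derivative in $y$, it follows from \eqref{main} by induction that $X$ and $q$ are smooth in $(\lambda,y^2)$ for $y<1$. Moreover $r^2r_y=\lambda^3y^2V_\lambda(q)$. Thus \eqref{ansatz} defines a homeomorphism from the closed unit ball of $\R^3$ onto $\{|x|\leq R(t)\}$, which is a smooth diffeomorphism in the interior.

We have $\rho r^2r_y=W^3y^2$. This gives the continuity equation, the value of the mass, and $\pa_r\phi=m/r^2$. By the definition of $V$, we have $P(\rho)=\lambda^{-4}W^4q$. Since $\pa_y(W^4q)=-yW^3G$,
\begin{equation}\label{force}
\pa_r\sqrt{1+\rho^{2/3}}=\frac{\pa_rP(\rho)}\rho=\frac{r^2\,\pa_y(W^4q)}{\lambda^4W^3y^2}=-\frac{yX^{\frac23}}{\lambda^2}G.
\end{equation}
Together with \eqref{defG}, this is the momentum equation.

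By \eqref{force}, $\pa_r(\rho^{2/3})$ is continuous up to $y=1$ and negative there. The quantities $r_t/r$, $r_{tt}$ and
$$-\dv u=\pa_t\log\rho=\Gamma^{-1}\pa_t\log(\lambda^{-4}q),$$
where $\pa_t$ is taken at fixed $y$, are also continuous up to $y=1$. Hence $u$ and $\rho^{2/3}$ are $\mathcal C^1$ up to the boundary. Consequently $\rho$ is $\mathcal C^1$ across the boundary, and \eqref{EP} holds everywhere for any $\mathcal C^1$ extension of $u$.
\end{proof}

\subsection{The linearized operator}
If $V_\lambda$ is replaced by $V_0$, then $(X,\beta)=(1,2\delta)$ solves \eqref{main}, by \eqref{defG0} and \eqref{algebra}. Consider a variation $(\xi,\gamma)$ of this pair, and let $\eta=\frac12(\gamma-D\gamma)$ be the variation of $\theta$. The variation of $G$ is
\begin{equation}\label{dG}
\tfrac13\left(\mathcal P\xi-4G_0\xi-3\eta\right),\qquad\mathcal P:=\delta(2D^2+D-3)=2\delta\left[\big(D+\tfrac14\big)^2-\tfrac{25}{16}\right].
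\end{equation}
Since $V_0'(\frac14)=-3$, the linearization of \eqref{main} is
$$\mathcal L(\xi,\eta)=\xi+T\left(\mathcal P\xi-4G_0\xi-3\eta\right).$$
The operator $L$ in the next lemma is the usual radial pulsation operator, compare \cite{GW,HJ}.

\begin{lemma}\label{le:T}
{\rm (i)} The operator $I$ is bounded from $L^2(\tilde\nu)$ to $L^2$. The operator $T$ is bounded from $L^2$ to $L^3$, from $L^3$ to $L^6$, and from $L^6$ to $\mathcal C([0,1])$.

\noindent{\rm (ii)} The operator $L=T^{-1}-4G_0$ is self-adjoint and nonnegative on $L^2$, with compact resolvent. Its kernel consists of the constants.
\end{lemma}

\begin{proof}
H\"older's inequality gives
$$
|Jg|\lesssim y^{-\frac12}(1-y)^{-2}\|g\|_2,\qquad|Jg|\lesssim(1-y)^{-\frac43}\|g\|_3,\qquad|Jg|\lesssim(1-y)^{-\frac23}\|g\|_6.
$$
Applying $I$, we find $|Tg|\lesssim y^{-1/2}(1-y)^{-1}\|g\|_2$ and $|Tg|\lesssim(1-y)^{-1/3}\|g\|_3$. These two weights belong to $L^3$ and $L^6$ respectively. If $g\in L^6$, then $Jg$ is continuous on $[0,1)$ and integrable, so $Tg$ is continuous on $[0,1]$ and $\|Tg\|_\infty\lesssim\|g\|_6$.

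Since $y^{-1/2}(1-y)^{-2}\in L^2(\tilde\nu)$, the operator $J:L^2\to L^2(\tilde\nu)$ is Hilbert--Schmidt. It is injective and its adjoint is $I$. Thus $T=J^*J$ is compact, positive and injective, and $L$ is self-adjoint on the range of $T$, with compact resolvent. Let $\xi=Tg$ and $f=Jg$. By the Cauchy--Schwarz inequality $\xi^2=(If)^2\leq I(f^2)$, so that by \eqref{algebra},
$$4(G_0\xi,\xi)\leq4\langle JG_0,f^2\rangle=\langle f,f\rangle=(T^{-1}\xi,\xi).$$
Equality holds only if $f$ is constant. Conversely, $T(4G_0)=1$ shows that $L1=0$.
\end{proof}

\begin{lemma}[Inversion of $\mathcal L$]\label{le:inv}
Let $k\geq1$, $l=\max(k,2)$ and $F\in\Y^k\cap\Y^l(L^2)$. There exist $\xi\in\Y^k\cap\Y^l(L^2)$ and a scalar $\eta\in\Y^l$ such that $\mathcal L(\xi,\eta)=F$.
\end{lemma}

\begin{proof}
Let $f=4G_0F-\mathcal PF+3\eta$, where the scalar $\eta\in\Y^l$ is chosen so that $(f,1)=0$. Then $f\in\Y^k\cap\Y^l(L^2)$. For $\xi=F+\zeta$, the equation becomes
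\begin{equation}\label{zeta}
\zeta=T(f+4G_0\zeta-\mathcal P\zeta),\qquad\hbox{that is}\qquad\mathcal P\zeta+L\zeta=f.
\end{equation}
If $\delta=0$, then $\mathcal P=0$, and we take $\zeta=L^{-1}f$ in the orthogonal complement of the constants. If $\delta>0$, let $\mathcal A=\frac1{2\delta}L-\frac{25}{16}$ and
$$
\zeta(\lambda)=\frac1{2\delta}\int_0^\infty e^{-\frac\tau4}\,\frac{\sin(\tau\sqrt{\mathcal A})}{\sqrt{\mathcal A}}\,f(e^{-\tau}\lambda)\,d\tau.
$$
Since $\mathcal A\geq-\frac{25}{16}$, the operator acting on $f$ under the integral has norm at most $\tau e^\tau$. As $l\geq2$, the integral converges and can be differentiated with $D$ any number of times. By Duhamel's formula, the second equation in \eqref{zeta} holds on each eigenspace of $L$. Since $f-\mathcal P\zeta\in L^2$, it follows that $\zeta$ is in the domain of $L$ and solves \eqref{zeta}.

In both cases $\zeta\in\Y^l(L^2)$. The first equation in \eqref{zeta} and Lemma \ref{le:T} (i) now give successively $\zeta\in\Y^k(L^3)$, $\zeta\in\Y^k(L^6)$ and $\zeta\in\Y^k$.
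\end{proof}

\subsection{Collapse profile and collapse law}

\begin{proposition}\label{prop:profile}
There exist $\bar X$, $\bar G$ and a scalar function $\beta$ such that
\begin{equation}\label{size}
\bar X-1,\ \bar G-G_0\in\Y^1\cap\Y^2(L^2),\qquad\beta-2\delta-C_0\lambda\in\Y^2,
\end{equation}
and
\begin{equation}\label{approx}
\bar X=IV_\lambda(J\bar G),\qquad\Psi:=G[\bar X,\beta]-\bar G\in\Y^\infty.
\end{equation}
\end{proposition}

\begin{proof}
Set $\Phi(X,\beta)=X-IV_\lambda(JG[X,\beta])$. We claim that if $X-1,\ \beta-2\delta\in\Y^1$ and $\xi,\gamma\in\Y^k$ with $k\geq1$, where $\beta$ and $\gamma$ are scalar, then
\begin{equation}\label{gain}
\Phi(X+\xi,\beta+\gamma)-\Phi(X,\beta)-\mathcal L\big(\xi,\tfrac12(\gamma-D\gamma)\big)\in\Y^{k+1}.
\end{equation}
Indeed, $G$ is a smooth function of $(\mu,X,DX,D^2X,\beta,D\beta)$. By Taylor's formula, $G[X+\xi,\beta+\gamma]-G[X,\beta]$ equals \eqref{dG} modulo $\Y^{k+1}$. Let $q=JG[X,\beta]$ and $\tilde q=JG[X+\xi,\beta+\gamma]$. Then $q-\frac14\in\Y^1$ and $\tilde q-q\in\Y^k$, so that $V_0(\tilde q)-V_0(q)=-3(\tilde q-q)$ modulo $\Y^{k+1}$. Finally, by \eqref{V2},
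$$\big|D^j\big[(V_\lambda-V_0)(\tilde q)-(V_\lambda-V_0)(q)\big]\big|\lesssim\lambda^k\kappa,$$
and by \eqref{layer} the image of this bracket under $I$ belongs to $\Y^{k+1}$. This proves \eqref{gain}.

We start from $X_0=1$ and $\beta_0=2\delta+C_0\lambda$. Then $\theta=\delta$, $G[X_0,\beta_0]=G_0$ and $\Phi(X_0,\beta_0)=I[(V_0-V_\lambda)(\frac14)]$. Since $\kappa\leq\lambda^2W^{-2}$ and $W^{-2}\in L^2(\tilde\nu)$, we deduce from \eqref{V2}, \eqref{layer} and Lemma \ref{le:T} (i) that
$$\Phi(X_0,\beta_0)\in\Y^1\cap\Y^2(L^2).$$
Assume that $\Phi(X_{k-1},\beta_{k-1})\in\Y^k\cap\Y^l(L^2)$ for some $k\geq1$, with $l=\max(k,2)$. Let $(\xi_k,\eta_k)$ be given by Lemma \ref{le:inv} for $F=-\Phi(X_{k-1},\beta_{k-1})$. We correct the law of $\lambda$ by
$$\gamma_k(\lambda)=-2\lambda\int_0^\lambda\frac{\eta_k(z)}{z^2}\,dz.$$
Since $l\geq2$, we have $\gamma_k\in\Y^l$, and $\frac12(\gamma_k-D\gamma_k)=\eta_k$. By \eqref{gain}, the pair $X_k=X_{k-1}+\xi_k$, $\beta_k=\beta_{k-1}+\gamma_k$ satisfies $\Phi(X_k,\beta_k)\in\Y^{k+1}$, and the induction continues.

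We sum the corrections by Borel's procedure. Multiply $(\xi_k,\gamma_k)$ by $1-\chi(\lambda/\tau_k)$, where $\tau_k\to0$ is so small that the product and its first $k$ derivatives $D^j$ are bounded by $2^{-k}\lambda^{k-1}$. Adding these products to $(X_0,\beta_0)$, we obtain $(X_\infty,\beta)$ with $X_\infty-X_k,\ \beta-\beta_k\in\Y^{k+1}$ for all $k$. By \eqref{gain}, $\Phi(X_\infty,\beta)\in\Y^\infty$. Set
$$\bar G=G[X_\infty,\beta],\qquad\bar X=X_\infty-\Phi(X_\infty,\beta).$$
Then \eqref{approx} holds, as well as the statements on $\bar X$ and $\beta$ in \eqref{size}. Finally $G[1,\beta]-G_0=\delta-\theta\in\Y^2$, and $\bar G-G[1,\beta]$ is a combination of $D^j(X_\infty-1)$, $j\leq2$, with coefficients in $\Y^0$. This gives the statement on $\bar G$.
\end{proof}

The function $\beta$ is now fixed, and we write $G[X]=G[X,\beta]$ and $\bar q=J\bar G$. Recall that $C_0>0$ if $\delta=0$. We can therefore fix $\lambda_*\in(0,1)$ such that on $(0,\lambda_*]$,
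$$\tfrac12\leq\bar X\leq2,\qquad\bar G\geq\tfrac12\min G_0,\qquad|\bar q-\tfrac14|\leq\tfrac1{16},$$
and such that $b=\sqrt\beta$ is well defined and satisfies
\begin{equation}\label{b}
\lambda\lesssim b^2\lesssim1,\qquad|D^jb|\lesssim b,\qquad|D^j\theta|\lesssim b^2\qquad(j\geq0).
\end{equation}
We have $b\approx1$ if $M>\Mch$, and $b\approx\lambda^{1/2}$ if $M=\Mch$. The two cases are treated together.

\section{Existence proof assuming uniform estimates}

\subsection{Uniform estimates in the rescaled time}
Define the rescaled time $s$ by
$$\pa_s=bD=-\lambda^{\frac32}\pa_t.$$
It increases with $\lambda$, that is, away from the singularity. We write $\dot f=\pa_sf$ and $f^{(k)}=\pa_s^kf$, and we keep describing time intervals by the values of $\lambda$. In this variable,
\begin{equation}\label{Gs}
G[X]=\frac13X^{-\frac43}\Big(\ddot X+\frac b2\dot X\Big)-\frac29X^{-\frac73}\dot X^2-\theta X^{-\frac13}+\mu X^{-\frac43}.
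\end{equation}
We look for a solution $X=\bar X+\eps$ of \eqref{main}. Define the functions $\mathcal F$ and $\mathcal H$ by
$$
\mathcal F(s,y,\eps,\dot\eps,\ddot\eps)=G[\bar X+\eps]-G[\bar X],\qquad\mathcal H(s,y,p)=V_\lambda(\bar q+p)-V_\lambda(\bar q).
$$
By \eqref{approx}, with $g=G[X]-\bar G$, the equation \eqref{main} is equivalent to
\begin{equation}\label{exact}
g=\mathcal F(s,y,\eps,\dot\eps,\ddot\eps)+\Psi,\qquad p=Jg,\qquad h=\mathcal H(s,y,p),\qquad\eps=Ih.
\end{equation}

We approximate \eqref{exact} by ordinary differential equations. For each large integer $n$, choose a finite partition of $[0,1]$ into intervals of length at most $\frac1n$, on each of which $\bar X(\lambda,\cdot)$ and $\bar G(\lambda,\cdot)$ oscillate by at most $\frac1n$, for all $\lambda\in[\frac1n,\lambda_*]$. Let $y^\sharp$ be the midpoint of the interval containing $y$, and let $f^\sharp(y)=f(y^\sharp)$. Let $\Pi=\Pi_n$ be the averaging over these intervals with respect to $\nu$. It is the orthogonal projection of $L^2$ onto the step functions, it preserves positivity, and it has norm one on every $L^\alpha$. We seek step functions $\eps$ and $g$ such that
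\begin{equation}\label{disc}
\left\{\begin{array}{l}
g=\mathcal F(s,y^\sharp,\eps,\dot\eps,\ddot\eps)+\chi(n\lambda)\Psi^\sharp,\\[2pt]
\eps=\Pi Ih,\quad\hbox{where}\quad h=\mathcal H(s,y,p),\quad p=Jg,\\[2pt]
\eps=g=0\quad\hbox{for }\lambda\leq\frac1n.
\end{array}\right.
\end{equation}
Set
\begin{equation}\label{coef}
a=\frac13(\bar X^\sharp+\eps)^{-\frac43},\qquad c=-\pa_qV_\lambda(\bar q+p),\qquad\ell=\frac43\frac{\bar G^\sharp}{\bar X^\sharp}.
\end{equation}
We work in the open set where $\|\eps\|_\infty<\frac14$ and $\|p\|_\infty<\frac1{16}$, so that $a\approx1$ and $c\approx\omega$.

The first line of \eqref{disc} is affine in $\ddot\eps$ with coefficient $a$, and so it determines $\ddot\eps$. Given the initial condition, the second line is equivalent to its derivative
$$\Pi I(cJ\dot g)=\Pi I\big((\pa_s\mathcal H)(s,y,p)\big)-\dot\eps.$$
This determines $\dot g$, because $(\Pi I(cJf),f)=\langle cJf,Jf\rangle>0$ for every step function $f\neq0$. Hence \eqref{disc} is a smooth finite dimensional differential system for $(\eps,\dot\eps,g)$. It has a unique maximal solution, which we denote by $(\eps_n,g_n)$.

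\begin{proposition}[Uniform estimates]\label{prop:unif}
There exists $\lambda_0\in(0,\lambda_*)$, independent of $n$, such that $(\eps_n,g_n)$ is defined on $(0,\lambda_0]$. Moreover, for all $k,N\geq0$ there is a constant $C_{k,N}$, independent of $n$, such that
$$\|\eps_n^{(k)}\|_\infty+\|g_n^{(k)}\|_\infty\leq C_{k,N}\lambda^N\qquad\hbox{on }(0,\lambda_0].$$
\end{proposition}

\subsection{Proof of Theorem \ref{thm:1} assuming Proposition \ref{prop:unif}}
We first pass to the limit. The functions $p_n^{(k)}=Jg_n^{(k)}$ are uniformly bounded and satisfy $|\pa_yp_n^{(k)}|\lesssim(1-y)^{-1}$. By the Arzel\`a--Ascoli theorem, along a subsequence they all converge locally uniformly on $(0,\lambda_0]\times[0,1)$. The same is then true of the functions $h_n^{(k)}$. By \eqref{V1} we have $|h_n^{(k)}|\lesssim\omega$, and $\omega\to0$ as $y\to1$, locally uniformly in $\lambda$. Thus $h_n$ converges with all its time derivatives in $\mathcal C([0,1])$, locally uniformly in $\lambda$, to a limit $h$.

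It follows that $\eps_n=\Pi_nIh_n$ converges to $\eps=Ih$ with all its time derivatives, uniformly in $y$ and locally uniformly in $\lambda$. By the first line of \eqref{disc}, $g_n$ converges to $g=\mathcal F(s,y,\eps,\dot\eps,\ddot\eps)+\Psi$. So \eqref{exact} holds. Since $D=b^{-1}\pa_s$ and $b^{-1}\lesssim\lambda^{-1/2}$, Proposition \ref{prop:unif} gives $\eps,g\in\Y^\infty$. Hence $X=\bar X+\eps$ solves \eqref{main}, and with $G=G[X]$,
\begin{equation}\label{final}
X-1,\ G-G_0\in\Y^1\cap\Y^2(L^2).
\end{equation}
After reducing $\lambda_0$, Lemma \ref{le:red} applies and gives (i).

We normalize the time by $t=-\int_0^\lambda\sqrt{z/\beta(z)}\,dz$. By \eqref{size}, $\lambda\sim\sqrt{C_0}\,|t|$ if $\delta=0$, and $\lambda\sim(9\delta/2)^{1/3}|t|^{2/3}$ if $\delta>0$. By \eqref{final},
$$r=\lambda y(1+O(\lambda)),\qquad\frac{r_t}r=\frac{\lambda_t}\lambda\Big(1+\frac{DX}{3X}\Big)=\frac{\lambda_t}\lambda(1+O(\lambda)).$$
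This proves (ii) and the statement on $u$ in (iii). Next, $\lambda\rho^{1/3}=WV_\lambda(q)^{-1/3}$ with $q=\frac14+O(\lambda)$. Where $W\geq\lambda$, this equals $W(1+O(\lambda+\kappa))=W+O(\lambda)$, by \eqref{V1} and \eqref{V2}. Where $W\leq\lambda$, it is $O(W^{4/5}\lambda^{1/5})=O(\lambda)$, by \eqref{V1}. Since $W$ is Lipschitz and $r/R=y+O(\lambda)$, (iii) follows.

It remains to compute the energy. From $(U-3P)'=(1+\rho^{2/3})^{-1/2}$ we get $0\leq U-3P\leq\frac32\rho^{2/3}$, and $\int\rho^{2/3}\lesssim\lambda$ by H\"older's inequality. Changing variables and using \eqref{algebra} and \eqref{main},
\begin{gather*}
\frac12\int\rho|u|^2=\frac{2\pi\beta}\lambda\big\|(1+D)X^{\frac13}\big\|_2^2,\qquad\frac12\int|\nabla\phi|^2=\frac{4\pi}\lambda(\mu,X^{-\frac13}),\\
3\int P(\rho)=\frac{4\pi}\lambda\langle q,V_\lambda(q)\rangle=\frac{4\pi}\lambda(G,X).
\end{gather*}
We use the $L^2$ bounds in \eqref{final}, together with $G_0-\mu=-\delta$ and $4\pi(1,1)=\int|x|^2W^3dx$. This gives
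$$E=\frac1\lambda\Big(\frac\beta2-\delta\Big)\int|x|^2W^3dx+O(\lambda)=E_0+O(\lambda).$$
The energy is constant, and so $E=E_0$. \qed

\subsection{Bootstrap estimates}\label{sec:boot}
We are left with the proof of Proposition \ref{prop:unif}. We drop the index $n$ and set
$$\Xi_k=\sum_{j=0}^k|\eps^{(j)}|.$$
Let $K\geq16$. In Sections \ref{sec:diff} and \ref{sec:energy} and in Lemma \ref{le:refined}, we assume that the solution of \eqref{disc} exists on an interval $[\frac1n,\lambda_1)$ with $\lambda_1\leq\lambda_*$, and that on this interval
\begin{equation}\label{boot}
\|\Xi_{10}\|_\infty\leq\lambda^2,\qquad\|\Xi_{K-6}\|_\infty\leq B_K\lambda^2.
\end{equation}
All constants may depend on $K$ and $B_K$, but not on $n$ or $\lambda_1$. The exponent $N$ is arbitrary, and only the constants written $C_N$ depend on it.

\section{The differentiated equations}\label{sec:diff}

\begin{lemma}\label{le:diff}
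For $0\leq k\leq K$,
\begin{equation}\label{diffeq}
g^{(k)}=a\eps^{(k+2)}-\ell\eps^{(k)}+R_k,\qquad h^{(k+1)}=-cp^{(k+1)}+\tilde R_k,
\end{equation}
where
\begin{gather}
|R_k|\lesssim b^2|\eps|+b\sum_{j=1}^{k+1}|\eps^{(j)}|+C_N\lambda^N,\label{Rk}\\
|\tilde R_0|\lesssim b(\kappa+b^2)\omega|p|,\qquad|\tilde R_k|\lesssim b^2\omega|p|+b\,\omega\sum_{j=1}^k|p^{(j)}|\quad(k\geq1).\label{tRk}
\end{gather}
Moreover,
\begin{equation}\label{dots}
|g|+|p|\lesssim\lambda^2,\qquad|\dot a|+|\dot\ell|\lesssim b^3,\qquad|\dot c|\lesssim b(\kappa+b^2)\omega.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{size} and \eqref{b}, we have $\lambda^2\lesssim b^3$ and
\begin{equation}\label{slow}
|\pa_s^j\bar X|+|\pa_s^j\bar G|+|\pa_s^j\bar q|\lesssim b^j\lambda\lesssim b^3\qquad(j\geq1).
\end{equation}
All time derivatives of $\chi(n\lambda)\Psi^\sharp$ are bounded by $C_N\lambda^N$, uniformly in $n$. By \eqref{boot} and the first line of \eqref{disc}, $g^{(j)}=O(\lambda^2)$ for $j\leq K-8$. The same bound holds for $p^{(j)}=Jg^{(j)}$.

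Now differentiate $\mathcal F$ or $\mathcal H$ along the solution at most $K+1$ times. A factor $\eps^{(j)}$ with $j>K-6$, or $p^{(j)}$ with $j>K-8$, has received at least $K-7$ of these derivatives. Since $2(K-7)>K+1$, each term contains at most one such factor. All its other factors $\eps^{(j)}$ or $p^{(j)}$ are $O(\lambda^2)$.

From \eqref{Gs}, with all coefficients evaluated at $y^\sharp$,
$$\mathcal F=\tfrac13\bar X^{-\frac43}\ddot\eps-\ell\eps+f_1\dot\eps+f_0\eps+\big(a-\tfrac13\bar X^{-\frac43}\big)\ddot\eps+\mathcal Q(s,y^\sharp,\eps,\dot\eps),$$
where
$$f_1=\frac b6\bar X^{-\frac43}-\frac49\bar X^{-\frac73}\pa_s\bar X,\qquad f_0=\frac29\bar X^{-\frac{10}3}(\pa_s\bar X)^2-\theta\bar X^{-\frac43}-\frac43\frac\Psi{\bar X}.$$
The function $\mathcal Q$ vanishes to second order at $\eps=\dot\eps=0$, and its derivatives in $(s,\eps,\dot\eps)$ are bounded. We have $|\pa_s^jf_1|\lesssim b$ and $|\pa_s^jf_0|\lesssim b^2$ for $j\geq0$. Apply $\pa_s^k$. The coefficient of $\eps^{(k+2)}$ is $a$. The other linear terms, apart from $-\ell\eps^{(k)}$, satisfy \eqref{Rk} by these bounds and \eqref{slow}. The other nonlinear terms are $O(\lambda^2\Xi_{k+1})$ by the preceding count. This proves \eqref{Rk}.

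On $V_\lambda(\bar q+p)$, at fixed $p$, the operator $D$ acts as $\sigma\pa_\sigma+(D\bar q)\pa_q$. Hence \eqref{V1} and \eqref{size} give, for the partial derivatives of $\mathcal H$,
\begin{equation}\label{Hder}
|\pa_p^l\mathcal H|\lesssim\omega,\qquad|\pa_s^i\pa_p^l\mathcal H|\lesssim b^i(\kappa+\lambda)\omega\qquad(i\geq1,\ l\geq0).
\end{equation}
The remainder $\tilde R_k$ is a sum of terms $(\pa_s^i\pa_p^l\mathcal H)\,p^{(j_1)}\cdots p^{(j_l)}$, with $i+j_1+\dots+j_l=k+1$ and $1\leq j_1,\dots,j_l\leq k$. If $l=0$, the term is $O(b^{k+1}(\kappa+\lambda)\omega|p|)$, since $\mathcal H(s,y,0)=0$. If $l=1$, then $i\geq1$ and the term is $O(b\,\omega|p^{(j_1)}|)$. If $l\geq2$, it is $O(\lambda^2\omega|p^{(j)}|)$, where $j$ is the largest of the orders. This proves \eqref{tRk}. The bounds on $\dot a$, $\dot\ell$ and $\dot c$ follow from \eqref{slow}, \eqref{Hder} and $|\dot\eps|+|\dot p|\lesssim\lambda^2$.
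\end{proof}

\section{The energy functional}\label{sec:energy}

For $0\leq k\leq K$, the energy of the $k$-th derivative is the sum of a kinetic, an internal and a gravitational part,
$$H_k=\frac12\big(a\eps^{(k+1)},\eps^{(k+1)}\big)+\frac12\big\langle cp^{(k)},p^{(k)}\big\rangle-\frac12\big(\ell\eps^{(k)},\eps^{(k)}\big).$$
For a large constant $A$, set
$$S=Ab^2\|\eps\|_2^2+\sum_{k=0}^KA^{-k}H_k.$$
We compare $S$ with $\cN=\sum_{k=0}^K\cN_k$, where
\begin{align*}
\cN_0&=\|\dot\eps\|_2^2+b^2\|\eps\|_2^2+\big\langle(\kappa+b^2)\omega p,p\big\rangle,\\
\cN_k&=\|\eps^{(k+1)}\|_2^2+\big\langle\omega p^{(k)},p^{(k)}\big\rangle\qquad(k\geq1).
\end{align*}

\begin{proposition}[Coercivity of $S$]\label{prop:coer}
If $A$ is large enough, then $S\gtrsim\cN$.
\end{proposition}

\begin{proposition}[Time variation of $S$]\label{prop:var}
For this value of $A$, we have $|\dot S|\lesssim b\,\cN+C_N\lambda^N\cN^{\frac12}$.
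\end{proposition}

\subsection{Coercivity of $S$}
At the minimal mass, the internal and gravitational parts of $H_0$ almost cancel in the direction of scaling. The sign of their sum comes from the inequality $\Gamma>\frac43$.

Let $\bar V$, $\bar c$ and $\bar\Gamma$ be the values of $V_\lambda$, $-\pa_qV_\lambda$ and $\Gamma$ at $q=\bar q$. The operator $\Pi I$ preserves positivity, and $I\bar V=\bar X$ by \eqref{approx}. So the Cauchy--Schwarz inequality gives
$$\eps^2=(\Pi Ih)^2\leq(\Pi\bar X)\;\Pi I\big(h^2/\bar V\big).$$
By the choice of the partition and $\frac1n\leq\lambda$, we have $\Pi\bar X\leq(1+C\lambda)\bar X^\sharp$ and $\bar G^\sharp\leq(1+C\lambda)\bar G$. Using \eqref{algebra}, we deduce
$$(\ell\eps,\eps)\leq\frac43(1+C\lambda)\big(\bar G,I(h^2/\bar V)\big)=\frac43(1+C\lambda)\big\langle\bar q,h^2/\bar V\big\rangle.$$
By \eqref{V1}, \eqref{V3} and $|p|\lesssim\lambda^2$, we have $h^2\leq(1+C\lambda^2)\bar c\,c\,p^2$ and $\bar q\,\bar c/\bar V=1/\bar\Gamma$. Therefore
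$$(\ell\eps,\eps)-C\lambda\|\eps\|_2^2\leq\Big\langle\frac4{3\bar\Gamma}cp,p\Big\rangle.$$
Since $1-\frac4{3\bar\Gamma}\approx\kappa$ by \eqref{V3}, and $\lambda\lesssim b^2$, we obtain
$$H_0+Cb^2\|\eps\|_2^2\gtrsim\|\dot\eps\|_2^2+\langle\kappa\omega p,p\rangle.$$
Directly from the definition of $H_0$, we also have $b^2\langle cp,p\rangle\leq2b^2H_0+Cb^2\|\eps\|_2^2$. As $b\lesssim1$, these two bounds give a constant $c_0>0$ such that, for all large $A$,
$$H_0+Ab^2\|\eps\|_2^2\geq c_0\cN_0.$$
For $k\geq1$, the gravitational part of $H_k$ is controlled by the kinetic part of the previous order. After reducing $c_0$, we thus have $H_k\geq c_0\cN_k-C\cN_{k-1}$. Summing with the weights $A^{-k}$, for $A\geq2C/c_0$, proves Proposition \ref{prop:coer}.

\subsection{Time variation of $S$}
Since $g^{(k)}$ is a step function, the second line of \eqref{disc} and \eqref{algebra} give
$$\big(g^{(k)},\eps^{(k+1)}\big)=\big(g^{(k)},Ih^{(k+1)}\big)=\big\langle p^{(k)},h^{(k+1)}\big\rangle.$$
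We insert \eqref{diffeq} on both sides. The terms containing $\eps^{(k+2)}$ and $p^{(k+1)}$ are exactly those of $\dot H_k$, and we find
\begin{align*}
\dot H_k={}&\frac12\big(\dot a\eps^{(k+1)},\eps^{(k+1)}\big)+\frac12\big\langle\dot cp^{(k)},p^{(k)}\big\rangle-\frac12\big(\dot\ell\eps^{(k)},\eps^{(k)}\big)\\
&-\big(R_k,\eps^{(k+1)}\big)+\big\langle\tilde R_k,p^{(k)}\big\rangle.
\end{align*}
The first line is $O(b\,\cN)$ by \eqref{dots}. By \eqref{Rk}, $\|R_k\|_2\lesssim b\,\cN^{1/2}+C_N\lambda^N$. By \eqref{tRk}, $|\langle\tilde R_0,p\rangle|\lesssim b\,\cN_0$, and for $k\geq1$,
$$\big|\big\langle\tilde R_k,p^{(k)}\big\rangle\big|\lesssim b\Big(\langle b^2\omega p,p\rangle^{\frac12}+\sum_{j=1}^k\cN_j^{\frac12}\Big)\cN_k^{\frac12}\lesssim b\,\cN.$$
Finally $|\dot b|\lesssim b^2$, so that
$$\big|\pa_s(b^2\|\eps\|_2^2)\big|\lesssim b^3\|\eps\|_2^2+b^2\|\eps\|_2\|\dot\eps\|_2\lesssim b\,\cN_0.$$
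Proposition \ref{prop:var} follows.

\section{End of the proof of Proposition \ref{prop:unif}}

\begin{lemma}[Refined estimates]\label{le:refined}
Under the assumptions of \S\ref{sec:boot}, for every $N$,
$$\|\Xi_{K-5}\|_\infty\leq C_N\lambda^N\qquad\hbox{on }[\tfrac1n,\lambda_1).$$
\end{lemma}

\begin{proof}
Recall that $\pa_s=bD$ and $b^{-2}\lesssim\lambda^{-1}$. Propositions \ref{prop:coer} and \ref{prop:var}, the latter with $N+1$ in place of $N$, give
$$\lambda\pa_\lambda S\leq CS+C_N\lambda^{2N},$$
where $C$ does not depend on $N$. Moreover $S=0$ at $\lambda=\frac1n$. For $2N>C$, we integrate the derivative of $\lambda^{-C}S$ and obtain $S\leq C_N\lambda^{2N}$. Since $\|\Xi_{K+1}\|_2^2\lesssim\lambda^{-1}\cN$ and $N$ is arbitrary,
\begin{equation}\label{L2}
\|\Xi_{K+1}\|_2\leq C_N\lambda^N\qquad\hbox{for all }N.
\end{equation}

We now exchange time derivatives for integrability. Let $k\leq K-1$. By Lemma \ref{le:diff} and $|h|\lesssim|p|$,
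$$|g^{(k)}|\lesssim\Xi_{k+2}+C_N\lambda^N,\qquad|h^{(k)}|\lesssim\sum_{j\leq k}|p^{(j)}|\leq J\sum_{j\leq k}|g^{(j)}|.$$
As $\eps^{(k)}=\Pi Ih^{(k)}$, we get the pointwise inequality
$$\Xi_k\lesssim\Pi T\,\Xi_{k+2}+C_N\lambda^N.$$
We apply it three times, together with Lemma \ref{le:T} (i):
$$\|\Xi_{K-5}\|_\infty\lesssim\|\Xi_{K-3}\|_6+C_N\lambda^N\lesssim\|\Xi_{K-1}\|_3+C_N\lambda^N\lesssim\|\Xi_{K+1}\|_2+C_N\lambda^N.$$
The lemma follows from \eqref{L2}.
\end{proof}

Take first $K=16$ and $B_{16}=1$, so that \eqref{boot} reduces to $\|\Xi_{10}\|_\infty\leq\lambda^2$. This bound holds near $\lambda=\frac1n$, where $\eps$ vanishes to infinite order. As long as it holds, Lemma \ref{le:refined} and \eqref{dots} give
$$\|\Xi_{10}\|_\infty\leq C\lambda^3,\qquad\|g\|_\infty+\|p\|_\infty\leq C\lambda^2,$$
with $C\geq1$ independent of $n$. Fix $\lambda_0<\lambda_*$ such that $C\lambda_0\leq\frac1{32}$. For $\lambda\leq\lambda_0$, the bootstrap bound is then strictly improved, and $(\eps,\dot\eps,g)$ stays in a compact subset of the domain of the differential system. By continuity, the solution exists and satisfies $\|\Xi_{10}\|_\infty\leq\lambda^2$ on all of $(0,\lambda_0]$.

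On this interval, the conclusion of Lemma \ref{le:refined} for some $K\geq16$ implies \eqref{boot} for $K+1$, with $B_{K+1}$ independent of $n$. By induction, $\|\Xi_k\|_\infty\leq C_{k,N}\lambda^N$ for all $k$ and $N$. The bounds on $g^{(k)}$ follow from the first line of \eqref{disc}. This completes the proof of Proposition \ref{prop:unif}, and hence of Theorem \ref{thm:1}.

\appendix

\section{Proof of Lemma \ref{le:profiles}}\label{appA}

Let $(W,\delta)$ be a profile. The function $\frac12(W')^2+\frac14W^4-3\delta W$ has derivative $-\frac2y(W')^2\leq0$ and is positive at $y=1$. So it is positive on $[0,1]$. At a critical point of $W$ we therefore have $W^3>12\delta$, and $W''<0$ by \eqref{profile}. Every critical point is thus a strict local maximum, and it follows that $y=0$ is the only one.

Let $\Delta\phi=W^3$. Integrating the identity $-W'/y=\mu-\delta$ against $4\pi\,d\nu$ gives
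$$\frac34\int W^4dx=\frac12\int|\nabla\phi|^2dx-\delta\int|x|^2W^3dx.$$
If $\delta>0$, comparison with \eqref{sharp} shows that $\int W^3dx>\Mch$.

For $\tau\geq0$, let $W_\tau$ be the regular radial solution of $\Delta W_\tau+W_\tau^3=3\tau$ with $W_\tau(0)=1$. The Lane--Emden function $W_0$ has a first zero \cite{Ch39}, and this zero is simple. By continuous dependence, there is a maximal interval $[0,\tau_*)$ on which $W_\tau$ has a simple first zero $y_\tau$, and $y_\tau$ is continuous in $\tau$. Then $(y_\tau W_\tau(y_\tau\,\cdot),\,y_\tau^3\tau)$ is a profile. Its mass $M(\tau)$ is continuous, $M(0)=\Mch$, and $M(\tau)>\Mch$ for $\tau>0$. The lemma holds with $\Mgw=\sup_{[0,\tau_*)}M(\tau)$.

\section{Proof of Corollary \ref{cor}}\label{appB}

If $M<\Mch$, then by \eqref{below} every weak limit of $\rho(t)$ lies in $L^{4/3}$ and has no atom. The case $M=\Mch$ is contained in Theorem \ref{thm:1}. For $M>\Mch$, we surround a collapsing star of mass $\Mch$ by a shell of mass $M-\Mch$, which we construct with Makino's symmetrization \cite{Ma86}. Consider
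\begin{equation}\label{shell}
\left\{\begin{array}{l}
\pa_tw+v\cdot\nabla w+\frac13w\dv v=0,\\[3pt]
\displaystyle\pa_tv+v\cdot\nabla v+\frac{w\nabla w}{\sqrt{1+w^2}}=-\nabla\Delta^{-1}(w^3)-\chi(|x|)\frac{\Mch\,x}{4\pi|x|^3}.
\end{array}\right.
\end{equation}
At $t=0$ we take $v=0$, and $w\geq0$ smooth, radial, supported in $\{3<|x|<4\}$, with $\int w^3=M-\Mch$.

After multiplication of the first equation by $3(1+w^2)^{-1/2}$, the system is symmetric hyperbolic with smooth coefficients. Its right-hand side maps bounded sets of $H^3(\R^3)$ to bounded sets of $H^3(\R^3)$. On such sets it is Lipschitz for the $L^2(\R^3)$ norm, because $\nabla\Delta^{-1}$ is bounded from $L^{6/5}(\R^3)$ to $L^2(\R^3)$. Under these conditions, Kato's theorem \cite{Ka} gives a unique solution in $\mathcal C([t_1,0],H^3)\cap\mathcal C^1([t_1,0],H^2)$ for some $t_1<0$. It is of class $\mathcal C^1$, and spherically symmetric by uniqueness. By the first equation, $w\geq0$, and $w$ remains supported in $\{2<|x|<5\}$ if $|t_1|$ is small.

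Let $(\rho,u)$ be given by Theorem \ref{thm:1} with mass $\Mch$, and reduce $|t_1|$ so that it is defined and $R(t)<1$ on $[t_1,0)$. By Newton's theorem, the shell exerts no force on the star, and the force of the star on the shell is the last term of \eqref{shell}. Hence the density $\rho+w^3$, with a $\mathcal C^1$ velocity equal to $u$ for $|x|\leq1$ and to $v$ for $|x|\geq2$, is a classical solution of mass $M$. Its weak limit as $t\uparrow0$ has an atom of mass $\Mch$ at the origin.

\begin{thebibliography}{99}

\bibitem{Ch31} S. Chandrasekhar, \emph{The maximum mass of ideal white dwarfs}, Astrophys. J. 74 (1931), 81--82.

\bibitem{Ch39} S. Chandrasekhar, \emph{An Introduction to the Study of Stellar Structure}, University of Chicago Press, 1939.

\bibitem{CHLWW} G.-Q. Chen, F. Huang, T. Li, W. Wang and Y. Wang, \emph{Global finite-energy solutions of the compressible Euler--Poisson equations for general pressure laws with large initial data of spherical symmetry}, Comm. Math. Phys. 405 (2024).

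\bibitem{CCL} M. Cheng, X. Cheng and Z. Lin, \emph{Expanding solutions near unstable Lane--Emden stars}, Comm. Math. Phys. (2025).

\bibitem{CS} D. Coutand and S. Shkoller, \emph{Well-posedness in smooth function spaces for moving-boundary 1-D compressible Euler equations in physical vacuum}, Comm. Pure Appl. Math. 64 (2011), 328--366.

\bibitem{FrLe} J. Fr\"ohlich and E. Lenzmann, \emph{Dynamical collapse of white dwarfs in Hartree- and Hartree--Fock theory}, Comm. Math. Phys. 274 (2007), 737--750.

\bibitem{FL98} C.-C. Fu and S.-S. Lin, \emph{On the critical mass of the collapse of a gaseous star in spherically symmetric and isentropic motion}, Japan J. Indust. Appl. Math. 15 (1998), 461--469.

\bibitem{GW} P. Goldreich and S. V. Weber, \emph{Homologously collapsing stellar cores}, Astrophys. J. 238 (1980), 991--997.

\bibitem{GHJ} Y. Guo, M. Had\v zi\'c and J. Jang, \emph{Continued gravitational collapse for Newtonian stars}, Arch. Ration. Mech. Anal. 239 (2021), 431--552.

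\bibitem{GHJ2} Y. Guo, M. Had\v zi\'c and J. Jang, \emph{Larson--Penston self-similar gravitational collapse}, Comm. Math. Phys. 386 (2021), 1551--1601.

\bibitem{GHJS} Y. Guo, M. Had\v zi\'c, J. Jang and M. Schrecker, \emph{Gravitational collapse for polytropic gaseous stars: self-similar solutions}, Arch. Ration. Mech. Anal. 246 (2022), 957--1066.

\bibitem{HJ} M. Had\v zi\'c and J. Jang, \emph{Nonlinear stability of expanding star solutions of the radially symmetric mass-critical Euler--Poisson system}, Comm. Pure Appl. Math. 71 (2018), 827--891.

\bibitem{Ka} T. Kato, \emph{The Cauchy problem for quasi-linear symmetric hyperbolic systems}, Arch. Ration. Mech. Anal. 58 (1975), 181--205.

\bibitem{LMR} S. Le Coz, Y. Martel and P. Rapha\"el, \emph{Minimal mass blow up solutions for a double power nonlinear Schr\"odinger equation}, Rev. Mat. Iberoam. 32 (2016), 795--833.

\bibitem{LMR08} M. Lemou, F. M\'ehats and P. Rapha\"el, \emph{Stable self-similar blow up dynamics for the three dimensional relativistic gravitational Vlasov--Poisson system}, J. Amer. Math. Soc. 21 (2008), 1019--1063.

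\bibitem{LY} E. H. Lieb and H.-T. Yau, \emph{The Chandrasekhar theory of stellar collapse as the limit of quantum mechanics}, Comm. Math. Phys. 112 (1987), 147--174.

\bibitem{LS} T. Luo and J. Smoller, \emph{Nonlinear dynamical stability of Newtonian rotating and non-rotating white dwarfs and rotating supermassive stars}, Comm. Math. Phys. 284 (2008), 425--457.

\bibitem{LXZ} T. Luo, Z. Xin and H. Zeng, \emph{Well-posedness for the motion of physical vacuum of the three-dimensional compressible Euler equations with or without self-gravitation}, Arch. Ration. Mech. Anal. 213 (2014), 763--831.

\bibitem{Ma86} T. Makino, \emph{On a local existence theorem for the evolution equation of gaseous stars}, in Patterns and Waves, North-Holland, 1986, 459--479.

\bibitem{Ma92} T. Makino, \emph{Blowing up solutions of the Euler--Poisson equation for the evolution of gaseous stars}, Transport Theory Statist. Phys. 21 (1992), 615--624.

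\bibitem{Me90} F. Merle, \emph{Construction of solutions with exactly $k$ blow-up points for the Schr\"odinger equation with critical nonlinearity}, Comm. Math. Phys. 129 (1990), 223--240.

\bibitem{RS} P. Rapha\"el and J. Szeftel, \emph{Existence and uniqueness of minimal blow-up solutions to an inhomogeneous mass critical NLS}, J. Amer. Math. Soc. 24 (2011), 471--546.

\end{thebibliography}

\end{document}
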